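# All moments of Dirichlet $L$-functions over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k$ and every prime power $q\ge q_0(k)$, we prove the Conrey–Farmer–Keating–Rubinstein–Snaith asymptotic for the $2k$-th moment of Dirichlet $L$-functions to a single modulus over $\mathbb F_q[T]$, with a power-saving error term. The modulus and the characteristic are arbitrary, and the estimate is uniform in the twist. For large $q$ this proves a prediction of Sawin.

## 1. Introduction

### 1.1. Previous results

The conjectures of [KS, CFKRS] predict an asymptotic formula for the average of $|L(\frac12,\chi)|^{2k}$ over the primitive characters of one large modulus. Over $\mathbb Z$ it is known for $k\le2$; see Young [Yo] and Wu [Wu]. Over $\mathbb F_q[T]$ with $q$ fixed, the best results we know are these.

* Tamam [Ta] and Andrade–Yiasemides [AY] proved asymptotics for $k\le 2$. Upper bounds of the conjectured order are known for all $k$ [BaG].
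* For the modulus $T^n$, Sawin [S2] derived all moments from an unproved cohomological hypothesis. His unconditional results [S1, S2] allow at most one complex conjugate factor.
* For prime power moduli, Sawin [S3, Prediction 4.1] conjectured a formula for moments twisted by $\chi(a)$, with a power saving uniform in $a$, and proved it for $k=1$. Using wild Kloosterman sums, he showed that in characteristic $p$ the exponent saved is at most $1/(p^v+1)$ when $k\ge p^v$.

All moments of the different family of quadratic characters were computed for large $q$ in [BDPW, MPPR]. We know of no earlier asymptotic with $k\geq3$ for a single modulus and fixed $q$.

### 1.2. New results

The positive constants $C,\delta$ and all implied constants depend only on $k$ unless stated otherwise. They may change from line to line.

Let $\mathfrak m$ be an effective divisor of degree $n=N+2\ge3$ on $\mathbb P^1_{\mathbb F_q}$, with ring of functions $\mathcal O_{\mathfrak m}$. Put $U=\mathbb P^1\setminus\mathfrak m$. Let $G=G_{\mathfrak m}=\mathcal O_{\mathfrak m}^\times/\mathbb G_m$ be the generalized Jacobian, of dimension $N+1$. Fix a trivialization of $\mathcal O(1)$ on $\mathfrak m$. An effective divisor $f$ on $U$ is a binary form up to scalars, so it has a class $[f]\in G$. Put $|f|=q^{\deg f}$.

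We write $\sum^*$ for a sum over primitive characters of $G(\mathbb F_q)$. For these, Weil's theorem gives
$$\mathcal L(x,\chi)=\sum_f\chi(f)|f|^{-1/2}x^{\deg f}=\det(1-x\Theta_\chi),\qquad \Theta_\chi\in \mathrm U(N).$$
The choice $\mathfrak m=(M)+\infty$ gives the odd primitive Dirichlet characters modulo $M$. The choice $\mathfrak m=(M)$ gives the even ones, with the Euler factor at $\infty$ included.

For $\lambda_1\ge\dots\ge\lambda_N$ in $\mathbb Z$, let $s_\lambda$ be the corresponding irreducible character of $\mathrm U(N)$, and put $|\lambda|=\sum|\lambda_i|$.

**Theorem A.** *For all $q$, all $\mathfrak m$, all $a\in G(\mathbb F_q)$, and all $\lambda$ with $|\lambda_i|\le k$,*
$$\Big|\sum\nolimits^*_\chi\chi(a)s_\lambda(\Theta_\chi)\Big|\le C^Nq^{N+C-\delta|\lambda|}.$$

For $x,y\in\mathbb C^k$, define
$$\mathcal M_a(x,y)=\sum\nolimits_\chi^*\chi(a)\prod_{i=1}^k\mathcal L(x_i,\chi)\mathcal L(y_i,\bar\chi),\qquad \Pi(x,y)=\prod_{i,j}(1-x_iy_j).$$
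For coprime effective divisors $g,h$ on $U$, written multiplicatively, put $C_{g,h}=\sum^*_\chi\chi(a)\chi(h)\bar\chi(g)$ and
$$A_{g,h}(x,y)=\Pi(x,y)\sum_{gf_1\cdots f_k=hf_1'\cdots f_k'}\ \prod_{i=1}^k\frac{x_i^{\deg f_i}y_i^{\deg f_i'}}{|f_if_i'|^{1/2}}.$$
This is holomorphic for $|x_i|,|y_i|<q^{1/4}$; see §7. If $B(x,y)$ is symmetric in $x$ and in $y$, its sum over swaps is the following function of $z=(z_1,\dots,z_{2k})$:
$$\operatorname{Sw}(B)(z)=\prod_{j>k}z_j^{-N}\sum_{\substack{S\subset\{1,\dots,2k\}\\|S|=k}}\frac{B(z_S,z_{S^c}^{-1})}{\Pi(z_S,z_{S^c}^{-1})}\prod_{j\notin S}z_j^N .$$

**Theorem B.** *There is $q_0(k)$ such that the following holds for every prime power $q\ge q_0(k)$. For all $\mathfrak m$ and $a$, all $N/2\le N'\le N$, and $|z_1|=\dots=|z_{2k}|=1$,*
$$\mathcal M_a(z_1,\dots,z_k;z_{k+1}^{-1},\dots,z_{2k}^{-1})=\sum_{\deg gh\le N'}C_{g,h}\operatorname{Sw}(A_{g,h})(z)+O\big(q^{(1-\delta)N+C}\big).$$

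Take $\mathfrak m=(\pi^e)+\infty$ with $e\ge5$, $N'=N-2\deg\pi$ and $z_j=q^{-\alpha_j}$. This gives Prediction 4.1 of [S3] for $q\ge q_0(k)$, in every characteristic. (We orient $g,h$ in the diagonal condition as in the $k=1$ computation there.)

**Corollary C.** *Fix $q\ge q_0(k)$. Let $\mathcal X$ be the set of odd, or of even, primitive characters modulo $M$. As $\deg M\to\infty$,*
$$\frac1{|\mathcal X|}\sum_{\chi\in\mathcal X}|L(\tfrac12,\chi)|^{2k}\sim a_k(M)\prod_{j=0}^{k-1}\frac{j!}{(j+k)!}\,(\deg M)^{k^2},$$
*where, with $P$ running over monic irreducibles,*
$$a_k(M)=\prod_{P\mid M}(1-|P|^{-1})^{k^2}\prod_{P\nmid M}\Big((1-|P|^{-1})^{k^2}\sum_{j\ge0}\frac{d_k(P^j)^2}{|P|^j}\Big).$$
*For the odd family, the untwisted shifted moment equals $|\mathcal X|\big(\operatorname{Sw}(A_{1,1})(z)+O_q(q^{-\delta N})\big)$. This is the full main term of [CFKRS].*

We do not compute $q_0$ or $\delta$, and the method does not reach small $q$.

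### 1.3. Method

The expansion of moments in the characters $s_\lambda$ follows [BuG, S2]. The sum in Theorem A is governed by stalks of a complex on $G$. Bounding them by the dimension of a singular locus, as in [HM, S1], gives no saving in the essential case.

We compute the stalks instead by vanishing cycles on the space of differentials $\omega$ with poles along $\mathfrak m$. These vanishing cycles factor over the $N$ zeros of $\omega$. A simple zero contributes $\wedge^k$ of a $2k$-dimensional space, and *the collision of two zeros imposes Plücker relations*. Cohomology near the top degree is therefore built from the coordinate ring of the Grassmannian $\operatorname{Gr}(k,2k)$ and small corrections. This forces $\lambda$ to be small.

The use of factorization and Koszul complexes is inspired by [EVW, GKR, KaS].

## 2. Tools

Through §6 we assume $k\ge2$, which suffices for Theorem A. We work over $\kappa=\overline{\mathbb F}_q$ except when taking traces. Sheaves have $\overline{\mathbb Q}_\ell$-coefficients, $\mathbf 1$ is the constant sheaf, and functors are derived. We suppress Tate twists and pullbacks along projections.

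**Excess.** Put $E=\overline{\mathbb Q}_\ell^{\,2k}$ and $X=\wedge^kE$. Our complexes are finite sums $\mathcal G=\bigoplus_\rho S_\rho E\otimes\mathcal G_\rho$ over partitions $\rho$, and our maps are $\mathrm{GL}(E)$-equivariant. The *excess* of $\rho$ is
$$\operatorname{ex}\rho=\sum_{j>k}\rho_j.$$
The excess of a polynomial representation is the largest excess of a constituent. Bounds on excess pass to subquotients and extensions, hence through spectral sequences. By the Littlewood–Richardson rule,
$$\operatorname{ex}(R\otimes R')\le\operatorname{ex}R+\deg R'.\tag{2.1}$$

**Symmetric powers.** For a smooth curve $O$, let $O_d$ be its $d$-th symmetric power. Direct image along addition of divisors gives a symmetric convolution product $*$ on sheaves on $\bigsqcup O_d$. The convolution power $\operatorname{Sym}^d(E_O)$ of the constant sheaf has stalk $\bigotimes_y\operatorname{Sym}^{m_y}E$ at $\sum m_yy$. Its weight decomposition is
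$$\operatorname{Sym}^d(E_O)=\bigoplus_{d_1+\dots+d_{2k}=d}\operatorname{add}_*\mathbf 1_{O_{d_1}\times\dots\times O_{d_{2k}}}.\tag{2.2}$$
We call this sheaf $F$ for every $d$. It *factorizes*: on pairs of disjoint divisors, where addition is étale, it pulls back to $F\boxtimes F$.

Let $\mathfrak r\neq0$ be effective, $O=\mathbb P^1\setminus\mathfrak r$, and $r=\dim G_{\mathfrak r}=\deg\mathfrak r-1$. The class map $O_d\to G_{\mathfrak r}$ is injective for $d\le r$. It is an affine space bundle for $d\ge r$, and we then call its fibres *slices for $\mathfrak r$*.

**A degree bound.** Suppose $\dim\operatorname{supp}\mathcal H^j\mathcal G\le-j-e$ for all $j$. For any locally closed $T$, the hypercohomology spectral sequence gives
$$H^j_c(T,\mathcal G)=0\quad\text{for }j>\dim T-e.\tag{2.3}$$

**Vanishing cycles.** For $W:T\to\mathbb A^1$, let $\Phi_W\mathcal G\in D^b_c(T)$ be the nearby cycles at $t=\infty$ of $\mathcal G\otimes L_\psi(tW)$, where $L_\psi$ is an Artin–Schreier sheaf. We use four properties.

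**(V1)** $\Phi_W$ is exact for the perverse $t$-structure and commutes with proper direct image. For any morphism $\gamma$ there is a base change map $\gamma^*\Phi_W\to\Phi_{W\gamma}\gamma^*$. It is compatible with composition and proper direct image, and is an isomorphism for smooth $\gamma$.

**(V2)** $\Phi_{W+W'}(\mathcal G\boxtimes\mathcal G')=\Phi_W\mathcal G\boxtimes\Phi_{W'}\mathcal G'$, and $\Phi_0$ is the identity.

**(V3)** If $\mathcal G$ is pulled back along $h:T\to T'$, then $\Phi_W\mathcal G$ vanishes wherever $(h,W)$ is smooth.

**(V4)** If $V$ is a vector space, $W=\langle h,v\rangle$ on $T\times V$ for some $h:T\to V^\vee$, and $\mathcal G$ is a complex on $T$, then
$$\operatorname{pr}_{T!}\Phi_W\mathcal G=\mathcal G|_{h=0}[-2\dim V].$$

The first two are standard properties of nearby cycles [Il, §4]. The third follows from them and the vanishing of $\Phi_x\mathbf 1$ on $\mathbb A^1$ [La, 1.3.1.2].

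Property (V4) is an analogue of dimensional reduction [Da]. We deduce it from Verdier's theorem: the specialization of a complex to the normal cone of $Z$, restricted to the zero section, is its restriction to $Z$ [Va, Proposition 1.4.2]. Compactify $V$ by a hyperplane $w=0$, and extend $\mathcal G\otimes L_\psi(W)$ by zero. Near the hyperplane, replacing $W$ by $tW$ is pullback under $w\mapsto w/t$. This is deformation to the normal cone. Thus the nearby cycles vanish on $w=0$, and so commute with $\operatorname{pr}_{T!}$. Finally, $\operatorname{pr}_{T!}L_\psi(tW)=\mathbf 1_{h=0}[-2\dim V]$.

In particular, on $\mathbb A^2$ the complex $\Phi_{zz'}\mathbf 1$ is a one-dimensional skyscraper at the origin, in degree $2$.

## 3. Reduction to a theorem on stalks

For $0\le D\le2kN$, put $d_0=D+kN$ and
$$\pi:U_D\times U_N^k\to G,\qquad(f,g_1,\dots,g_k)\mapsto[f]\big/\textstyle\prod_l[g_l].$$
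Let $Q=\pi_!F[d_0]$, with $F$ on the first factor. Put $Q'={}^p\tau_{\le0}Q$ and $Q''={}^p\tau_{>0}Q$.

**Theorem 3.1.** *For every $b\in G(\kappa)$ and $i\ge0$, we have $\operatorname{ex}H^{-i}(Q'_b)\le C(i+1)$.*

**Lemma 3.2.** *The simple perverse constituents of $Q''$ are constant.*

*Proof.* The complex $Q$ is a summand of a sum of iterated $!$-convolutions on $G$ of objects $J$, each the direct image of $\mathbf 1_U[1]$ under $x\mapsto[x]^{\pm1}$. Convolution with $J$ preserves complexes with constant constituents. For simple perverse $L$ we have
$$J*L=\operatorname{pr}_!\mu^*L[1]\in{}^pD^{\le1},\qquad\mu(x,g)=g[x]^{\mp1}.$$
By induction it suffices to show that ${}^pH^1(J*L)\neq0$ forces $L$ to be constant.

Take a simple quotient $L'$ of ${}^pH^1(J*L)$. Adjunction gives a nonzero map $\mu^*L[1]\to\operatorname{pr}^*L'[1]$. Both sides are simple, so it is an isomorphism. Hence $L$ is invariant under all translations by $[x]/[x']$. These generate $G$, so $L$ is lisse. Iterating the isomorphism shows that the pullback of $L$ to $U^d$ is constant.

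For large $d$, both maps $\pi_1(U^d)\to\pi_1(U_d)\to\pi_1(G)$ are surjective. The first comes from a finite surjection having a one-point fibre, and the second from an affine space bundle. So $L$ is constant. ∎

*Proof of Theorem A from Theorem 3.1.* By complex conjugation, assume $\sum\max(\lambda_i,0)\ge|\lambda|/2$. Let $\rho$ be the partition conjugate to $\lambda+(k^N)$, and let $D=|\rho|$. Then $\rho\subset(N^{2k})$ and $\operatorname{ex}\rho\ge|\lambda|/2$. The dual Cauchy identity is
$$\prod_{j=1}^{2k}\det(1-z_j\Theta)=\sum_{\rho\subset(N^{2k})}(-1)^{|\rho|}s_\rho(z)s_{\rho'}(\Theta).\tag{3.1}$$
By this and (2.2), the trace function of $F_\rho$ summed against $\chi$ is $\pm q^{D/2}s_{\rho'}(\Theta_\chi)$. Also $\sum_{\deg g=N}\bar\chi(g)=\pm q^{N/2}\det\Theta_\chi^{-1}$. By Lemma 3.2, $Q''_\rho$ has constant trace function. Thus the trace function $t$ of $Q'_\rho$ satisfies
$$\sum_b\chi(b)t(b)=\pm q^{d_0/2}s_\lambda(\Theta_\chi)\tag{3.2}$$
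for primitive $\chi$, with a sign independent of $\chi$.

Katz [Ka, Theorem 12] bounds the sum of the compactly supported Betti numbers of a scheme cut out in $\mathbb A^u$ by $v$ equations of degree at most $d$ by $3(d+2)^{u+v}$. Place a geometric point of $\mathfrak m$ at infinity. By (2.2), a stalk $Q_b$ is a sum of $N^{O(1)}$ cohomology complexes of varieties of the form
$$f_1\cdots f_{2k}=b\,g_1\cdots g_k,\qquad h\,g_1\cdots g_k=1\qquad\text{in }\mathcal O_{\mathfrak m}.$$
Here the $f_j,g_l$ are monic and $h\in\mathcal O_{\mathfrak m}$. There are $O(N)$ variables and equations, of degree at most $2k$. So each stalk of $Q$ has total dimension at most $C^N$.

The cohomology sheaves of $Q''$ are lisse. At the generic point they are those of $Q$ in degrees above $-\dim G$. Hence the same bound holds for $Q''$ and $Q'$.

The complex $Q'_\rho$ has weights at most $d_0$ [BBD, 5.1.14, 5.4.1]. Theorem 3.1 therefore gives $|t(b)|\le C^Nq^{d_0/2+C-\delta|\lambda|}$. Möbius inversion and orthogonality give
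$$\sum_{b\in G(\mathbb F_q)}\Big|\sum\nolimits^*_\chi\chi(b)\Big|\le2^n|G(\mathbb F_q)|\le(2q)^n.\tag{3.3}$$
Multiply (3.2) by $\chi(a)$, sum over $\chi$, and apply these two bounds. ∎

## 4. The local model

Here $\operatorname{Res}\phi$ means the sum of the finite residues of $\phi\,dx$. Let $T_s$ parametrize tuples $(f,g_1,\dots,g_k,\eta)$, where $f$ is monic of degree $ks$, each $g_l$ is monic of degree $s$, and $\eta\in\kappa[x]/(g)$ with $g=\prod g_l$. This is an affine space of dimension $3ks$. Put
$$w_s=-\operatorname{Res}(\eta f/g).$$

Where $fg$ and $f'g'$ are coprime, there is an étale map from $T_s\times T_{s'}$ to $T_{s+s'}$. It multiplies the polynomials and defines $\eta''$ by
$$\eta''f'/g'\equiv\eta\pmod g,\qquad\eta''f/g\equiv\eta'\pmod{g'}.$$
It pulls $w_{s+s'}$ back to $w_s+w_{s'}$.

Let $\mathcal S_s\subset T_s$ be the locus where, for some monic $\xi$,
$$g_1=\dots=g_k=\xi,\qquad f=\xi^k,\qquad\gcd(\eta,g)=\xi.$$
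It has dimension $ks$ and is smooth over $(\mathbb A^1)_s$, with connected fibres. Define
$$\mathcal A_s=\Phi_{w_s}(F)[2ks]\big|_{\mathcal S_s}.$$
By (V2), the $\mathcal A_s$ factorize, compatibly with permutations of the factors.

**Lemma 4.1.** *The complex $\mathcal A_s[ks]$ is perverse, and $\mathcal A_1$ is the constant sheaf $X$. On the cover of $T_1$ where $f=\prod(x-a_i)$ and $g_l=x-b_l$, there is near $\mathcal S_1$ a smooth map $\varpi=(z,z')$ to $\mathbb A^{2k}$ with*
$$w_1=\sum_{i=1}^k z_iz_i',\qquad\varpi^{-1}(0)=\mathcal S_1.$$
*Its differential is bijective on the $(a,b)$-directions.*

*Proof.* On a cover $f=\prod f_j$ from (2.2), differentiation shows that the critical points of $w_s$ are given by
$$f=g,\qquad f_j\mid\eta,\qquad g_l\mid\eta.\tag{4.1}$$
In the closed set $\{f=g,\ g_l\mid\eta\text{ for all }l\}$, the locus $\mathcal S_s$ is defined by the open condition $\deg\gcd(\eta,g)\le s$. Perversity follows from (V1) and (V3).

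For $s=1$, the function $w_1$ vanishes when all $z_i=a_i-b_i$ vanish. So $w_1=\sum z_iz_i'$ for regular functions $z_i'$. These vanish on $\mathcal S_1$, since $dw_1$ does. Translate a point of $\mathcal S_1$ so that $\xi=x$. With $\eta$ fixed, the quadratic part of $w_1$ is
$$-\eta'(0)\big(e_2(a)-e_1(a)h_1(b)+h_2(b)\big),$$
in terms of elementary and complete symmetric functions. The bilinear form of the bracket has matrix $\operatorname{diag}(-I_k,I_k)+vv^t$, with $v=(-1,\dots,-1,1,\dots,1)$. Its determinant is $\pm1$. This proves the assertions on $\varpi$ in every characteristic.

The vanishing cycles on this cover are thus constant of rank one on $\mathcal S_1$, in degree $2k$. The symmetric group permuting the $a_i$ acts by a character, so $\mathcal A_1$ is $\operatorname{Sym}^kE$ or $\wedge^kE$. By (4.1), the weight $(k,0,\dots,0)$ does not occur. Hence $\mathcal A_1=X$. ∎

We use perverse terminology for $\mathcal A_s$ with the shift understood. Where $\xi$ is squarefree, factorization identifies $\mathcal A_s$ with the pullback of $\operatorname{Sym}^s(X_{\mathbb A^1})$. No sign appears, since $2k$ is even.

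### 4.1. Two colliding zeros

Let $\Delta\subset\mathcal S_2$ be the smooth connected divisor where $\xi$ is a square, and let $j$ be the inclusion of its complement. Write
$$0\to\mathcal A'\to\mathcal A_2\to\mathcal A''\to0\tag{4.2}$$
for the kernel and image of $\mathcal A_2\to j_*j^*\mathcal A_2$.

By ordering the two roots, we see that the quotient of $j_*j^*\mathcal A_2$ by the intermediate extension is the constant sheaf $\operatorname{Sym}^2X$ on $\Delta$, in degree $1$. The subobject $\mathcal A''$ contains the intermediate extension. So it corresponds to a subrepresentation
$$Y\subset\operatorname{Sym}^2X.$$

**Proposition 4.2.** *Every common zero in $X^\vee$ of the quadrics $Y$ is a decomposable form.*

*Proof.* We have the multiplicity-free decomposition
$$\operatorname{Sym}^2X=\bigoplus_{t\text{ even}}S_{(2^{k-t},1^{2t})}E.$$
The summand $t=0$ contains the squares of the Plücker coordinates, so its only zero is the origin. The zeros of the summand $t=2$ are exactly the decomposable forms [EM, Theorem 2]. The weight $\mathbf d=(2^{k-2},1^4,0^{k-2})$ occurs only in these two summands. It therefore suffices to show that the weight space $Y_{\mathbf d}$ is nonzero.

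The weight $\mathbf d$ corresponds to the finite cover
$$f=f_1\cdots f_{k-2}\,\phi,\qquad\deg f_j=2,\qquad\phi=\prod_{i=1}^4(x-a_i).$$
Above $\mathcal S_2$ its critical locus has three components, one for each pairing of the $a_i$. They meet precisely above $\Delta$. We claim that near a point above $\Delta$, the function $w_2$ is the pullback under a smooth map of
$$x_1x_2x_3+\sum z_\nu z'_\nu.\tag{4.3}$$

Translate so that at this point $\xi=x^2$ and $\eta=x^2u$, with $u(0)\ne0$. Let the $z_\nu$ initially be the coefficients of $f_j-g_j$ for $j\le k-2$. Then
$$w_2=\sum z_\nu z_\nu'+w',\qquad w'=\mu(\phi-g_{k-1}g_k),$$
where $\mu$ is the functional $h\mapsto-\operatorname{Res}(\eta h/g_{k-1}g_k)$ on polynomials of degree at most $3$.

The map to $(z,a,g_{k-1},g_k,\mu)$ is smooth. On the locus $z=0$, $\phi=g_{k-1}g_k$, the $z'_\nu$ are $-\operatorname{Res}(\eta x^e/g_j)$ for $e=0,1$. Varying $f_j=g_j$ changes them by $\operatorname{Res}(u\,x^e\,\delta g_j/x^2)$, a nondegenerate pairing. Hence the map stays smooth when we adjoin the $z'_\nu$. It remains to treat $w'$.

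Put $v=x-a_1$ and $\mu_j=\mu(v^j)$, and write
$$\phi=v\prod_{i=1}^3(v+\alpha_i),\qquad g_{k-1}=v^2+bv+c,\qquad g_k=v^2+b'v+c'.$$
At our point $\mu_2=\mu_3=0$ and $\mu_1\neq0$. Set
$$r_3=e_1(\alpha)-b-b',\qquad r_2=e_2(\alpha)-bb'-c-c'.$$
Then $w'=\mu_3r_3+\mu_2r_2+\mu_1(e_3(\alpha)-bc'-b'c)-\mu_0cc'$. This rearranges to
$$w'=\mu_1\prod_{i=1}^3(\alpha_i-b)+(\mu_3-\mu_1b^2)r_3+(\mu_2+\mu_1b)r_2+c\big(\mu_1(b-b')-\mu_0c'\big).$$
Absorb the unit $\mu_1$ into the first factor of the cubic term. The nine displayed factors vanish at our point and have independent differentials. Indeed, modulo the differentials of the first eight we have $d\alpha_i=db$, $db'=2\,db$ and $dc=dc'=0$, so the ninth has differential $-\mu_1db\neq0$. This proves (4.3).

Suppose $Y_{\mathbf d}=0$. Images and intermediate extensions commute with finite direct image and smooth pullback. Hence the image of $\Phi_{x_1x_2x_3}\mathbf 1$ in its direct image from $\mathbb A^3\setminus0$ is the intermediate extension.

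On each punctured coordinate axis this complex is $\mathbf 1[-2]$. So it has the direct sum of $\mathbf 1[-2]$ on the three axes as a shifted perverse quotient. By (2.3) applied to the kernel, its $H^4_c$ has dimension at least $3$. But (V4) identifies this group with $H^2_c(\{x_1x_2=0\},\mathbf 1)$ for the union of two lines, which has dimension $2$. This is a contradiction. ∎

### 4.2. The Koszul complex

Let $K=\operatorname{Sym}X\otimes\wedge Y$ be the Koszul complex of the quadrics $Y$. Give $X$ weight $1$ and $Y$ weight $2$, and let $K_m$ be the part of weight $m$.

The homology $H(K)$ is a finitely generated $\operatorname{Sym}X$-module killed by $Y$. By Proposition 4.2 it is killed by a power of the ideal $I$ of the Grassmannian. Since $\operatorname{Sym}X/I=\bigoplus_mS_{(m^k)}E$ has excess zero, (2.1) gives
$$\operatorname{ex}H(K)\le C.\tag{4.4}$$
There are only finitely many possibilities for $Y$, so the constant does not depend on the characteristic.

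For a smooth curve $O$, let $Y^\vee_{2O}$ be the constant sheaf on the diagonal in $O_2$. Restriction to the diagonal gives a surjection $\operatorname{Sym}^2(X^\vee_O)\to Y^\vee_{2O}$. Extending it as a coderivation defines a complex $\mathcal K_s$ on $O_s$ with terms
$$\mathcal K_s^c=\operatorname{Sym}^{s-2c}(X^\vee_O)*\wedge^c(Y^\vee_{2O}).$$
Its stalk at $\sum m_yy$ is the complex $\bigotimes_yK_{m_y}^\vee$.

Let $\mathcal D_s$ be its Verdier dual. The $\mathcal D_s$ factorize, and $\mathcal D_s$ has a finite filtration with quotients
$$\mathcal T_c=\big(\operatorname{Sym}^{s-2c}(X_O)*\wedge^c(Y_{2O})\big)[2s-c],\qquad 0\le c\le s/2.\tag{4.5}$$
The support of $\mathcal T_c$ has dimension at most $s-c$. Thus (2.3) applies to $\mathcal D_s$ with $e=s$, and its stalks lie in degrees at most $-3s/2$.

The complex $\mathcal K_2$ is the subsheaf of $\operatorname{Sym}^2(X_O^\vee)$ with stalk $Y^\perp$ on the diagonal. Dualizing shows that $\mathcal D_2[-4]$ is the subobject of $j_*j^*\operatorname{Sym}^2(X_O)$ corresponding to $Y$. It therefore pulls back to $\mathcal A''$.

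Let $\mathcal S_s^\circ\subset\mathcal S_s$ be the open set where $\xi$ has no root of multiplicity at least $3$. Let $\nu_c$ be the finite map to $\mathcal S_s^\circ$ from the coprime locus in $\Delta^c\times\mathcal S^\circ_{s-2c}$. It forgets a marking of $c$ double roots.

**Lemma 4.3.** *On $\mathcal S^\circ_s$, the complex $\mathcal A_s$ has a finite filtration whose $c$-th quotient is a direct summand of*
$$\nu_{c*}\big(\mathcal A'^{\boxtimes c}\boxtimes\mathcal D_{s-2c}[-2(s-2c)]\big).$$

*Proof.* Étale locally, $\mathcal A_s$ is an external product of copies of $\mathcal A_1$ and $\mathcal A_2$. Filter it by the number of factors $\mathcal A'$ in (4.2). These filtrations agree on overlaps because $\mathcal A'$ vanishes off $\Delta$, so they descend.

The quotient $\operatorname{gr}^0$ and the pullback of $\mathcal D_s[-2s]$ are subobjects of the same direct image from the squarefree locus. They agree locally by the case $s=2$, so they are equal.

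On the étale cover marking $c$ coprime quadratic factors, $\operatorname{gr}^c$ projects onto $\mathcal A'^{\boxtimes c}\boxtimes\operatorname{gr}^0$. Adjunction gives a map from $\operatorname{gr}^c$ to the displayed direct image. Locally, it embeds each summand diagonally into $c!$ copies. It thus identifies $\operatorname{gr}^c$ with the invariants under permutation of the marks, which form a direct summand. ∎

## 5. Cohomology of slices

Let $\mathfrak r\neq0$, $O=\mathbb P^1\setminus\mathfrak r$ and $r=\deg\mathfrak r-1$.

**Proposition 5.1.** *Let $i\ge0$, $s\ge C(i+r+1)$ and $c_1>i+2r$. Let $S$ be any finite set of points. In a slice of $O_s$ for $\mathfrak r$, let $B$ be the open set of divisors that avoid $S$, have multiplicities at most $2$, and have at most $c_1$ double points. Then*
$$\operatorname{ex}H_c^j(B,\mathcal D_s)=O(i+r+1)\qquad\text{for }j\ge-2r-i.$$

*Proof.* **Step 1: all of $O_s$.** By Künneth, the filtration (4.5) gives a spectral sequence converging to $H_c^{-*}(O_s,\mathcal D_s)$. Its first page is the weight $s$ part of the free graded-commutative algebra on
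$$H_*(O)\otimes(X\oplus Y[1]).$$
The first differential is the derivation induced by $Y\subset\operatorname{Sym}^2X$ and the diagonal of $O$.

Since $O$ is connected and affine, this algebra is obtained from $K$ by adjoining $H_1(O)\otimes X$ in degree $1$ and $H_1(O)\otimes Y$ in degree $2$. Filter by the number of generators of the last kind. The associated graded differential is that of $K$. A monomial of homological degree at most $i$ in the adjoined generators has polynomial degree at most $ki$. By (4.4) and (2.1),
$$\operatorname{ex}H^j_c(O_s,\mathcal D_s)\le C+ki\qquad(j\ge-i).\tag{5.1}$$

**Step 2: a whole slice.** Let $\alpha:O_s\to G_{\mathfrak r}$ be the class map. Decompose $\operatorname{Sym}^{s-2c}(X_O)$ as in (2.2). If $s-2c\ge r\dim X$, every summand has a factor $O_t$ with $t\ge r$. That factor is an affine space bundle over $G_{\mathfrak r}$, so $\alpha_!\mathcal T_c$ is a constant complex. For the remaining $c$, the complex $\alpha_!\mathcal T_c$ lies in degrees at most $-c<-2r-i-1$.

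Thus $R^j\alpha_!\mathcal D_s$ is an iterated extension of constant sheaves for $j\ge-2r-i$. Suppose its $\rho$-part is nonzero for such a $j$, and take $j$ maximal. This part has a nonzero constant quotient, so
$$H_c^{j+2r}(O_s,\mathcal D_s)_\rho=H_c^{2r}(G_{\mathfrak r},R^j\alpha_!\mathcal D_s)_\rho\ne0.$$
By (5.1), the cohomology of a whole slice has excess at most $C+ki$ in degrees $j\ge-2r-i$.

**Step 3: removing bad points.** Call a point of a divisor *bad* if it lies in $S$ or has multiplicity at least $3$. Divisors with a marked bad point form a finite scheme over the slice. Let $\mathcal B$ be the direct image of $\mathbf 1$ from it. Wedging with the unit section gives a complex
$$\mathbf 1\to\mathcal B\to\wedge^2\mathcal B\to\cdots,$$
which resolves the extension by zero from the locus with no bad points.

The sheaf $\wedge^t\mathcal B$ is a summand of the compactly supported direct image from the space of divisors $Z$ with $t$ distinct marked bad points $y_1,\dots,y_t$. Stratify this space by their multiplicities $m_l$ and by which of them lie in $S$. Put $m=\sum m_l$, and let $t'$ be the number outside $S$. Then $t+2t'\le m$.

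With the $y_l$ fixed, $\mathcal D_s$ is $\mathcal D_{s-m}$ tensored with a constant complex. That complex has polynomial degree $km$ and lies in cohomological degrees at most $-3m/2$. By (2.3), the stratum contributes only in total degrees at most
$$-3m/2+2t'+t\le-m/2.$$
So only $m\le4r+2i$ matters.

For these strata, fix also the class of $Z-\sum m_ly_l$ modulo $\mathfrak r+\sum y_l$. The fixed data now have dimension at most $t+t'$, and the fibres are whole slices for $\mathfrak r+\sum y_l$. Cohomology of $\mathcal D_{s-m}$ in degree $j'$ on a fibre contributes in total degrees at most
$$j'-3m/2+2(t+t')+t\le j'+2t.$$
So only $j'\ge-2(r+t)-i$ matters. Step 2 and (2.1) bound its excess by $C+ki+km=O(i+r+1)$.

**Step 4: bounding the double points.** The closed locus with more than $c_1$ double points has dimension at most $s-c_1-1$. By (2.3), its cohomology lies in degrees below $-2r-i-1$. Removing it changes nothing in our range. ∎

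## 6. Proof of Theorem 3.1

Fix $i$. The excess is always at most $D\le2kN$. So we may assume $i+1\le\varepsilon N$, with $\varepsilon$ as small as we wish in terms of $k$. Replace $\pi$ by $a\pi$ with $a\in G(\kappa)$ arbitrary. It then suffices to treat the stalk at $1$. Divisors are now written additively.

Choose the coordinate $x$ so that $\infty\in\mathfrak m$, and identify $G$ with $\{b\in\mathcal O_{\mathfrak m}^\times:b(\infty)=1\}$. Put
$$V=H^0(\mathbb P^1,\Omega^1(\mathfrak m)),\qquad W(b,\omega)=\operatorname{Res}_{\mathfrak m}(b\omega).$$
The residue pairing between $\mathcal O_{\mathfrak m}/\kappa$ and $V$ is perfect. A nonzero $\omega$, as a section of $\Omega^1(\mathfrak m)$, has a zero divisor $Z=Z(\omega)$ of degree $N$.

Let $P=(\mathbb P^1)_D\times(\mathbb P^1)_N^k$. Let $\mathcal F$ on $P\times G$ be the extension by zero of $F$ from the graph of $\pi$. Put
$$\Phi=\Phi_W(\mathcal F)[d_0+2(N+1)]\qquad\text{on }P\times G\times V.$$
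By (V1),
$$\dim\operatorname{supp}\mathcal H^j\Phi\le-j-(N+1).\tag{6.1}$$

By (V3) and (V4), $\Phi_W(Q')[2(N+1)]$ is supported on $\{1\}\times V$, and its compactly supported cohomology is $Q'_1$. Its stalk at $\omega=0$ lies in degrees at most $-(N+1)$, by (V1). For $\omega\ne0$, Lemma 3.2 and (V3) give $\Phi_WQ''=0$. Since $P$ is proper, we conclude that
$$H^{-i}(Q'_1)\ \text{ is a quotient of }\ H^{-i}_c(\{\omega\neq0\},\Phi).\tag{6.2}$$

### 6.1. The support

**Lemma 6.1.** *On the support of $\Phi$ with $\omega\ne0$, we have $b=1$, $g_1=\dots=g_k=Z$, and $f\le2kZ$.*

*Proof.* The first assertion follows from (V3). Pass to a finite cover $f=\sum f_j$ from (2.2), and let $\phi$ be one of the $f_j$ or $g_l$. It suffices to show $\phi\le Z$, including when $\phi$ meets $\mathfrak m$.

For this proof only, use a coordinate with infinity outside $\phi$ and $\mathfrak m$. Represent these divisors by monic polynomials $\phi$ and $M$, and write $\omega=\xi\,dx/M$ with $\deg\xi\le N$. Given $u$ with $\deg u<\deg\phi$, divide with remainder: $Mu=h\phi+v$. Then $\phi+\tau v\equiv\phi(1-\tau h)\pmod M$. The map
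$$(\tau,\phi,b)\mapsto\big(\phi+\tau v,\ b(1-\tau h)^{\pm1}\big)$$
is the identity at $\tau=0$, and so is smooth near $\tau=0$. With the appropriate sign, the inverse image of the graph of $\pi$ is independent of $\tau$. So the pulled-back sheaf is independent of $\tau$.

By (V3), the $\tau$-derivative of $W$ must vanish on the support. Up to sign it is
$$\operatorname{Res}_{\mathfrak m}(h\omega)=\operatorname{Res}(\xi u/\phi)-\operatorname{Res}(\xi v/M\phi)=\operatorname{Res}(\xi u/\phi).$$
The last equality holds because $\xi v/M\phi=O(x^{-3})$. Vanishing for all $u$ means $\phi\mid\xi$. ∎

Let $\Sigma$ be the variety of pairs $(f,\omega)$ such that $\omega\ne0$, $f\le2kZ$, and $af$ and $\xi^k$ are linearly dependent in $\mathcal O_{\mathfrak m}$. Here $\xi$ is a form defining $Z$. The last condition holds on the support because linear dependence is a closed condition. So we may compute (6.2) on $\Sigma$, which is finite over $V\setminus0$.

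Call a point $y$ of $Z$ *ordinary* if
$$y\in U,\qquad\operatorname{mult}_yZ\le2,\qquad\operatorname{mult}_yf=k\operatorname{mult}_yZ.$$
Write $Z=Z_o+Z_e$ and $f=kZ_o+f_e$, where $Z_o$ is the ordinary part. Put
$$e=(Z_e,f_e),\qquad m=\deg Z_e,\qquad s=N-m.$$
Then $\deg f_e\le2km$. Let $\Sigma_e$ be the locus with a given $e$. If it is nonempty, $Z_o$ ranges over all divisors of degree $s$ on $U\setminus Z_e$ with multiplicities at most $2$.

**Lemma 6.2.** *The locus in $\Sigma$ with a given $m$ has dimension at most $N+1-m/(8k)$.*

*Proof.* Write $m=m_\partial+m_3+m_1$. These terms count, with multiplicity, the points of $Z_e$ in $\mathfrak m$, those in $U$ of multiplicity at least $3$, and the rest. Fix all multiplicities in $Z$ and $f$. Counting positions of points gives codimension at least $m_\partial+2m_3/3+(m_1-t)$, where $t$ is the number of points of the last kind. This suffices if $m_\partial>N/(2k)$.

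Otherwise neither $af$ nor $\xi^k$ is zero in $\mathcal O_{\mathfrak m}$, and $\mathfrak m'=\mathfrak m-\gcd(\mathfrak m,kZ)$ has degree greater than $N/2$. The linear dependence fixes the class in $G_{\mathfrak m'}$ of the part of $f-kZ$ lying on $U$.

Each of the $t$ points has a nonzero coefficient in $f-kZ$, of absolute value at most $2k$. Choose $t'=\min(t,\lfloor N/4k\rfloor)$ of them and fix all other points. There are only finitely many choices for these $t'$ points, because the class map to $G_{\mathfrak m'}$ is injective in each degree at most $2kt'\le N/2$. This adds $t'\ge t/(8k)$ to the codimension. ∎

### 6.2. Separating the ordinary zeros

Put $c_0=60k^2(i+1)$. Fix $e$ with $m\le8ki$, and set
$$\mathfrak n=f_e+kZ_e+\infty.$$
Since $\varepsilon$ is small, we have
$$\deg\mathfrak n+2kc_0\le N+1.\tag{6.3}$$

Let $B\subset\Sigma_e$ be a nonempty set obtained by fixing the restriction $\omega|_{\mathfrak n}$ and requiring $Z_o$ to have at most $c_0$ double points. The map $\omega\mapsto Z_o$ identifies $B$ with an open subset of a slice for $\mathfrak n-Z_e$, of the type in Proposition 5.1. Its dimension is $d=N+1-\deg\mathfrak n$.

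Define $\gamma:B\to\mathcal S_s^\circ$ by taking $\xi$ to be the monic polynomial of $Z_o$, and $\eta=\omega/dx\bmod\xi^k$.

**Lemma 6.3.** *We have $\Phi|_B\cong L\otimes\gamma^*\mathcal A_s$, where $L$ is a constant complex of representations of polynomial degree $\deg f_e$.*

*Proof.* **Coordinates.** Near $B$, use étale coordinates
$$f=f'+f_o,\qquad g_l=g_l'+g_{l,o},$$
with $(f',g'_l)$ near $(f_e,Z_e)$ and with $f_o,g_{l,o}$ on $U$. Let $g_o=\prod g_{l,o}$ and $R=f_o/g_o$, using monic polynomials. Substitute $b=b_eR$. Then $\mathcal F$ becomes $\mathcal F_e\boxtimes F$, where $\mathcal F_e$ is defined like $\mathcal F$ in the variables $\beta=(f',g'_l,b_e)$.

Let $\mathfrak B$ be the closure of the graph supporting $\mathcal F_e$. All points of $B$ have $\beta=\beta_0=(f_e,Z_e,\dots,Z_e,1)$ and $R=1$. If $\beta_0\notin\mathfrak B$, take $L=0$. Otherwise, shrink $\mathfrak B$ around $\beta_0$ and represent $f'$ and $g'=\prod g'_l$ by binary forms depending regularly on $\beta$.

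These forms have degree less than $n$, so they are nonzero in $\mathcal O_{\mathfrak m}$. Hence $b_eg'=\theta af'$ in $\mathcal O_{\mathfrak m}$ for a unit $\theta$ on $\mathfrak B$. With subscript $0$ denoting values at $\beta_0$, set
$$u_\beta=g'f'_0,\qquad v_\beta=(\theta/\theta_0)f'g'_0,\qquad H=v_\beta/u_\beta.$$
Then $b_eu_\beta=v_\beta$ in $\mathcal O_{\mathfrak m}$. At $\beta_0$ we have $H=1$ and $\operatorname{div}u_\beta=\mathfrak n-\infty$. We work where $f_o$ and $g_o$ are coprime to $u_\beta v_\beta$.

**Splitting the phase.** Choose a subspace $V'\subset V$ that restricts isomorphically to the sections of $\Omega^1(\mathfrak m)$ on $\operatorname{div}u_\beta$, for $\beta$ near $\beta_0$. Let $\omega'\in V'$ have the same restriction as $R\omega$.

The form $H(R\omega-\omega')$ has poles only at $\mathfrak m$ and $g_o$. Since $R\omega-\omega'$ is divisible by $u_\beta$, its residues at $\mathfrak m$ are those of $b_e(R\omega-\omega')$. The residue theorem gives
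$$W=\operatorname{Res}_{\mathfrak m}(b_e\omega')-\operatorname{Res}_{g_o}(HR\omega).$$
Write $W_e$ for the first term, a function on $\mathfrak B\times V'$. Then $(\mathcal F,W)$ is the pullback of $(\mathcal F_e\boxtimes F,\,W_e+w_s)$ along the map
$$\Gamma=\big(\beta,\ \omega';\ f_o,\ g_{l,o},\ H\omega/dx\bmod g_o\big)$$
to $\mathfrak B\times V'\times T_s$. We obtain a base change map
$$\Gamma^*\big(\Phi_{W_e}\mathcal F_e\boxtimes\Phi_{w_s}F\big)\to\Phi_W\mathcal F.\tag{6.4}$$
The pair $(\beta,\omega')$ is constant on $B$. So it suffices to show that (6.4) is an isomorphism at each point of $B$.

**Checking base change.** Suppose $Z_o$ has $c\le c_0$ double points. Étale locally, $T_s$ is $T_2^c\times T_1^{s-2c}$. At each simple point pass to the root cover of Lemma 4.1. This is allowed by (V1), since $F$ is a summand of a sum of copies of the direct image of $\mathbf 1$ from that cover.

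On these covers the sheaf and phase are smooth pullbacks under $\varpi$. By (V1), it is enough to show that the composite map to
$$\mathfrak B\times V'\times T_2^c\times(\mathbb A^{2k})^{s-2c}$$
is smooth. Source and target are smooth over $\mathfrak B$. We may therefore check surjectivity of the differential over $\beta_0$, where $H=1$.

First vary $\omega$ and the polynomials at the double points, keeping all $a_i,b_l$ at each simple point equal to the nearby zero of $\omega$. The $\varpi$-components then stay zero. These variations surject onto the tangent space of $V'\times T_2^c$. Indeed, by (6.3), we may prescribe $\omega$ independently on $\mathfrak n$ and on the divisors $2ky$ at the double points $y$.

Next fix $\omega$ and vary the $a_i,b_l$ at the simple points. At such a point $y$, the local $\eta$ is a unit times $\omega/dx$, reduced modulo $\prod(x-b_l)$. Its first-order variation vanishes at $y$, since $\omega(y)=0$ and $k\ge2$. This variation of $\eta$ is therefore tangent to $\mathcal S_1$. By Lemma 4.1, these variations surject onto the $\varpi$-components. Together the two kinds give the required surjectivity. ∎

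**Lemma 6.4.** *For $j\ge2d-i$, we have $\operatorname{ex}H^j_c(B,\gamma^*\mathcal A_s)=O(i+1)$.*

*Proof.* Apply Lemma 4.3 and proper base change. For the $c$-th piece, mark $c$ double points $y_l$ and map to $\Delta^c$. Each nonempty fibre is obtained by also fixing $\omega$ on $2k\sum y_l$. It has dimension $d'=d-2kc$. It is an open subset of a slice for
$$\mathfrak r=\mathfrak n-Z_e+(2k-2)\sum y_l,$$
of the type in Proposition 5.1, with $c_1=c_0-c$. On the fibre the complex is a stalk of $\mathcal A'^{\boxtimes c}$ tensored with $\mathcal D_{s-2c}[-2(s-2c)]$.

The compactly supported cohomology of the latter complex vanishes above degree $2d'$. Indeed, by (6.3), the locus with $c'$ further double points has codimension at least $c'$. The stalks there lie in degrees at most $c'$.

The complex $\mathcal A'^{\boxtimes c}[2kc]$ is perverse on a variety of dimension $(2k-1)c$. Its nonzero cohomology sheaves therefore satisfy
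$$h+2\dim\operatorname{supp}\mathcal H^h(\mathcal A'^{\boxtimes c})\le4kc-c.$$
So fibre cohomology of degree $j'$ contributes in total degrees at most $j'+4kc-c$. Only $c\le i$ and $j'\ge2d'-i$ can contribute in our range.

For these, $r=\deg\mathfrak r-1\le24k^2i+2ki$, so $c_1>i+2r$. Since $d'=s-2c-r$, Proposition 5.1 applies in exactly the required degrees. The stalk of $\mathcal A'^{\boxtimes c}$ adds at most $2kc$ to the excess. ∎

### 6.3. Conclusion

Decompose $\Sigma$ successively by

1. the degree of $\gcd(f,kZ)$;
2. the degree of the part of $Z$ supported on $\mathfrak m\cup\operatorname{supp}(f-kZ)$;
3. the degree of the remaining part of $Z$ having multiplicities at least $3$.

Each function is upper semicontinuous on the level sets of the preceding ones. On each resulting piece, these parts of $Z$ and $f$ commute with specialization. So $e$ is a morphism after a finite universal homeomorphism, which does not affect cohomology. Each piece is a union of sets $\Sigma_e$.

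The pieces with $m>8ki$ have dimension less than $N+1-i$, by Lemma 6.2. So do the closed loci with more than $c_0$ ordinary double points. By (6.1) and (2.3), these contribute nothing to (6.2).

Map each remaining piece to the space of pairs $(e,\omega|_{\mathfrak n})$. The nonempty fibres are the sets $B$, of constant dimension $d$. The squarefree locus is dense in $B$, and $\gamma^*\mathcal A_s$ is a nonzero sheaf in degree $0$ there. Hence the top degree $h$ of the complex $L$ in Lemma 6.3 is a constructible function on the base. Discard the strata where $L=0$.

On a stratum of dimension $\tau$ with given $h$, the estimate (6.1) and the bound $\dim\Sigma\le N+1$ give
$$\tau+d\le-h-(N+1),\qquad\tau+d\le N+1.$$
Thus $2\tau+2d+h\le0$. In the Leray spectral sequence, $H^j_c(B,\Phi)$ can contribute to total degree $-i$ only if
$$j\ge-i-2\tau\ge2d+h-i.$$
By Lemmas 6.3 and 6.4, these groups have excess $O(i+1)+\deg f_e=O(i+1)$. With (6.2), this proves Theorem 3.1, and hence Theorem A. ∎

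## 7. The moments

Now let $k\ge1$. Write $\|B\|_R$ for the supremum of $|B|$ on the polydisc $|x_i|,|y_i|\le R$. We may assume that $\delta\le1/8$ in Theorem A and that $q^\delta>2$.

**Swaps.** Let $B$ be symmetric in $x$ and in $y$, and holomorphic near the polydisc of radius $2$. Up to a monomial, $\operatorname{Sw}(B)$ is a symmetric function with at most simple poles on the diagonals $z_i=z_j$. It therefore has no poles there.

Apply the maximum principle on $r_j^{-1}\le|z_j|\le r_j$, with fixed distinct $r_j\in(1,2)$. The denominators are bounded below on the distinguished boundary, so
$$|\operatorname{Sw}(B)(z)|\le C^N\|B\|_2\qquad(|z_j|=1).\tag{7.1}$$

**Euler products.** For a place $P$ of $\mathbb P^1$, put $x_{P,i}=x_i^{\deg P}|P|^{-1/2}$, and define $y_{P,i}$ likewise. Let $\zeta_P=1$ for $P\in\mathfrak m$. Otherwise let
$$\zeta_P=\sum_{j\ge0}h_{j+v_P(h)}(x_P)\,h_{j+v_P(g)}(y_P),$$
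where the $h_j$ are complete symmetric functions. The zeta function of $\mathbb P^1$ gives
$$A_{g,h}=\prod_{i,j}(1-x_iy_j/q)^{-1}\prod_P\zeta_P\,\Pi(x_P,y_P).$$
For $P\nmid gh\mathfrak m$, the factor is $1$ plus terms of degree at least $4$ in $x_P,y_P$. This proves holomorphy for radius less than $q^{1/4}$. At radius $q^{1/8}$ these factors are $1+O(|P|^{-3/2})$. Bounding the other factors directly gives
$$\|A_{g,h}\|_{q^{1/8}}\le C^{N+\deg gh}|gh|^{-3/8}.\tag{7.2}$$

Coprime pairs with given degrees $\deg g,\deg h$ of sum at most $N$ have distinct classes $[h]/[g]$. By (3.3), for each such pair of degrees,
$$\sum|C_{g,h}|\le(2q)^n.\tag{7.3}$$
Hence $A=\sum_{\deg gh\le N'}C_{g,h}A_{g,h}$ satisfies $\|A\|_{q^\delta}\le C^Nq^{N+C}$.

As formal power series, $\Pi\mathcal M_a=\sum_{g,h}C_{g,h}A_{g,h}$. Moreover, $A_{g,h}$ vanishes to order at least $\deg gh$ at the origin. So $A$ and $\Pi\mathcal M_a$ agree in total degrees at most $N'$.

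**Schur expansion.** Write $z=(x,y^{-1})$. By (3.1) and the functional equation,
$$\mathcal M_a=\prod_jy_j^N\sum_{\rho\subset(N^{2k})}m_\rho s_\rho(z),\qquad m_\rho=\pm\sum\nolimits^*_\chi\chi(a)s_\lambda(\Theta_\chi),$$
where $\lambda=\rho'-(k^N)$. Write
$$\rho=(N-\beta_k,\dots,N-\beta_1,\alpha_1,\dots,\alpha_k).$$
Then $|\lambda|=|\alpha|+|\beta|$. Laplace expansion of Weyl's determinant along its first $k$ columns gives
$$\prod_jy_j^N\,s_\rho(z)=\operatorname{Sw}\big(s_\alpha(x)s_\beta(y)\big).$$
Therefore
$$\mathcal M_a=\operatorname{Sw}(B),\qquad B=\sum_\rho m_\rho s_\alpha(x)s_\beta(y).$$
Theorem A gives $\|B\|_{q^\delta}\le C^Nq^{N+C}$.

We claim that $B$ and $\Pi\mathcal M_a$ agree in total degrees at most $N$. Put $l_j=\rho_j+2k-j$. Multiply $\Pi\prod y_j^N\,s_\rho$ by the Vandermonde determinants of $x$ and $y$. Up to sign, the result is the determinant with rows
$$(x_i^{l_j})_j\qquad\text{and}\qquad(y_i^{N+2k-1-l_j})_j.$$
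Expand along the $x$-rows. The term assigning them the $k$ smallest $l_j$ gives $s_\alpha(x)s_\beta(y)$.

In any other term, some $x$-exponent and some $y$-exponent have sum at least $N+2k$. The remaining exponents have sum at least $(k-1)(k-2)$. After dividing by the Vandermonde determinants, the degree is at least
$$N+2k+(k-1)(k-2)-k(k-1)=N+2.$$
This proves the claim.

*Proof of Theorem B.* The function $B-A$ vanishes to order greater than $N/2$ at the origin. The Schwarz lemma gives
$$\|B-A\|_2\le C^Nq^{N+C}(2q^{-\delta})^{N/2}.$$
By (7.1), $|\mathcal M_a-\operatorname{Sw}(A)|\le C^Nq^{N+C-\delta N/2}$ on the unit torus. Choose $q_0$ with $C\le q_0^{\delta/4}$, and replace $\delta$ by $\delta/4$. ∎

*Proof of Corollary C.* Implied constants may now depend on $q$. Take $a=1$. Normalize classes so that a monic polynomial has its residue class modulo $M$, and so that $[\infty]=1$ in the even case. We have $\sum_{P\mid M}\deg P/|P|\ll\log N$. The usual count of primitive characters and the product defining $a_k(M)$ then give $|\mathcal X|\gg q^NN^{-C}$ and $a_k(M)\gg N^{-C}$.

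By (7.2) and (7.3), pairs with $\deg gh\ge N/4$ contribute to a power-saving error, after increasing $q_0$. Consider a pair of smaller degree that is not supported at infinity. Its two monic polynomials are distinct. So $[h]/[g]$ can be trivial in $G_{\mathfrak d}$, for $\mathfrak d\le\mathfrak m$, only if $\deg\mathfrak d\le N/4+1$. By Möbius inversion, all these pairs together contribute $O(C^Nq^{N/2})$.

For odd characters only $(1,1)$ remains. This proves the shifted formula. Write $A_M$ for $A_{1,1}$ in that case, so that $A_M(1,1)=a_k(M)$.

For even characters, the pairs supported at infinity have $C_{g,h}=|\mathcal X|$. Up to a negligible tail, their series sum to
$$A_M(x,y)\prod_i(1-x_i/\sqrt q)^{-1}(1-y_i/\sqrt q)^{-1}.$$
Let $A^*$ be this function in the even case, and $A_M$ in the odd case.

On $|z_j-1|\le j/N$, the Euler product gives
$$A^*/A^*(1,1)=1+O\Big(\frac1N\Big(1+\sum_{P\mid M}\frac{\deg P}{|P|}\Big)\Big)=1+O\Big(\frac{\log N}N\Big)$$
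at every swap of $z$. On the distinguished boundary of this polydisc, $|z_i-z_j|\ge1/N$. The maximum principle yields, at $z=(1,\dots,1)$,
$$\operatorname{Sw}(A^*)=A^*(1,1)\big(\operatorname{Sw}(1)+O(N^{k^2-1}\log N)\big).$$
Weyl's dimension formula gives
$$\operatorname{Sw}(1)=s_{(N^k)}(1^{2k})=\prod_{j=0}^{k-1}\frac{j!\,(N+j+k)!}{(j+k)!\,(N+j)!}\sim N^{k^2}\prod_{j=0}^{k-1}\frac{j!}{(j+k)!}.$$
In the even case, removing the Euler factor at infinity multiplies the moment by $(1-q^{-1/2})^{2k}$. This turns $A^*(1,1)$ into $a_k(M)$. ∎
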